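\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Non-uniqueness with bounded measurable viscosity]{Non-uniqueness for the planar Navier--Stokes equations with a bounded measurable, density-dependent viscosity}
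\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the weak solutions of P.-L.~Lions to the two-dimensional inhomogeneous Navier--Stokes equations are not unique whenever the viscosity depends on the density. In our example the fluid starts at rest, the density is arbitrarily close to a constant and smooth away from one point, and the force is small and H\"older continuous in space. The key is an unstable, time-periodic Stokes flow with transported viscosity that can be sustained by an arbitrarily weak force.
\end{abstract}
\maketitle

\section{Introduction}

\noindent The subject of this paper is the uniqueness of weak solutions to
\begin{align}\label{NS}
\left\{\begin{aligned}
\partial_t\rho+\dv(\rho u)=0,\qquad \dv u&=0 &&\text{in }(0,T)\times\Omega,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv(2\mu(\rho)Du)+\nabla\pi&=\rho f&&\text{in }(0,T)\times\Omega,\\
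u&=0&&\text{on }(0,T)\times\partial\Omega,
\end{aligned}\right.
\end{align}
where $\Omega\subset\IR^2$ and $Du=\sym\nabla u$. The density is merely transported. At each time, the viscous part of \eqref{NS} is therefore a generalized Stokes operator with bounded measurable coefficients.

Tolksdorf \cite{T} initiated the $\L^p$-theory of this operator with a view to nonlinear problems with rough data. He proved resolvent bounds and maximal regularity on $\IR^d$ for $|1/p-1/2|<1/d$, which in the plane is every $1<p<\infty$. The square root property \cite{HT} and the sharp ranges of exponents \cite{H} followed. The gradient estimates stop at $p=2+\eps$, so this theory leaves open whether \eqref{NS} is well posed.

Lions \cite[Ch.~2]{Lions} constructed global weak solutions for bounded densities and forces in $\L^2$, and raised the question of their uniqueness in two dimensions. For constant $\mu$, uniqueness is known for merely bounded densities \cite{DM2,HSWZ}. For variable $\mu$ close to a constant, Desjardins \cite{D} obtained additional regularity. The uniqueness results \cite{DM1,PZ,GG,LZ} need further regularity of the viscosity, which makes the velocity Lipschitz continuous. We show that uniqueness fails in general, for every non-constant viscosity law. To our knowledge, no counterexample was known.

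\begin{assumption}\label{Ass}
The domain $\Omega\subset\IR^2$ is bounded and smooth. The function $\mu\colon[0,\infty)\to(0,\infty)$ is smooth, and $\rho^*>0$ satisfies $\mu'(\rho^*)\ne0$.
\end{assumption}

A \emph{weak solution} is a distributional solution with $\rho\in\L^\infty\cap\C([0,T];\L^1)$ and $u\in\L^\infty(0,T;\L^2)\cap\L^2(0,T;\H^1_0)$ that attains its initial data and satisfies the energy inequality.

\begin{theorem}\label{Main}
Let Assumption~\ref{Ass} hold and let $T,\delta>0$. There exist
\begin{enumerate}
\item a density $\rho_*$ with $\|\rho_*-\rho^*\|_{\L^\infty}\le\delta$, which is smooth away from one point and lies in $\W^{1,p}(\Omega)$ for all $p<2$, and
\item a force $f$ with $\|f\|_{\L^\infty}\le\delta$, which lies in $\L^\infty(0,T;\W^{1,p}_0(\Omega))$ for all $p<\infty$,
\end{enumerate}
such that \eqref{NS} has two different weak solutions with initial density $\rho_*$ and initial velocity $0$. The velocity of one of them is smooth for $t>0$ and lies in $\C([0,T];\W^{1,p}_0(\Omega))$ for all $p<\infty$.
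\end{theorem}

The force is thus H\"older continuous in space with every exponent less than one. It is essential to our proof, and we do not settle the case $f=0$.

The proof has three parts. First, concentric layers of slightly different viscosities magnify a strain on its way to their center, as in the example of Meyers \cite{M}. With many layers, a tiny force produces a strong and rapidly rotating strain at the center. Rotation is needed because a back-and-forth Stokes flow undoes itself \cite{P}. Second, a suitable thin ring is unstable in this rotating strain. Third, we operate infinitely many such amplifiers one after another, at times accumulating at $t=0$, and pass a perturbation from each to the next.

The idea of deriving non-uniqueness from instability is due to Jia and \v{S}ver\'ak \cite{JS}. It was carried out, with singular forces, by Vishik \cite{V} and by Albritton, Bru\'e and Colombo \cite{ABC}. Chains of amplifications under a regular force appear in the blow-up constructions of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and a cascade starting at infinite frequency appears in \cite{CP}.

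Besides standard linear theory, we use the following facts from \cite[Sects.~2.1--2.4]{Lions}. Let the initial density lie between two positive constants, let the initial velocity lie in $\L^2_\sigma$, and let $f\in\L^2$. Then a weak solution exists. Its density keeps these bounds, every continuous function of $\rho$ is transported by $u$, and $u$ is weakly continuous in $\L^2$. If such data converge in $\L^2$ with uniform bounds on the densities, then a subsequence of solutions converges to a weak solution, and the velocities converge strongly in $\L^2((0,T)\times\Omega)$.

Finally, we fix notation. We may assume $0\in\Omega$ and $\mu(\rho^*)=1$. We write $\nu$ for viscosity fields and $\varrho$ for the local inverse of $\mu$, so that $\rho=\varrho(\nu)$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $x^\perp=(-x_2,x_1)$ and $(\nabla u)_{ij}=\partial_ju_i$. The divergence acts on rows, and $\vartheta$ is the polar angle. A function $g$ is \emph{even} if $g(-x)=g(x)$. Throughout, $\chi$ is a smooth cut-off with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$.

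\section{Rotating waves in a layered fluid}

\noindent Let $H_\beta=\L^2(\IR^2,\langle x\rangle^\beta\d x)$ for $0<|\beta|\le3/2$. Let $V_\beta$ consist of the solenoidal fields $v$ with $\nabla v\in H_\beta$ and $v/\langle x\rangle\in H_\beta$. If $\beta<0$, we also require mean zero on the unit disc. By Hardy's inequality, $\|\nabla v\|_{H_\beta}$ is a norm on $V_\beta$.

If $\|\nu-1\|_{\L^\infty}$ is small, the weighted Calder\'on--Zygmund estimate and a Neumann series show that
\begin{align}\label{Stokes}
-\dv(2\nu Dv)+\nabla p=\dv g,\qquad\dv v=0
\end{align}
has a bounded solution operator $\cG_\nu\colon H_\beta\to V_\beta$, with $p\in H_\beta$.

For an area-preserving diffeomorphism $X$ near the identity, put
\[
\cG^X_\nu g=(\nabla X)^{-1}\big[\cG_{\nu\circ X^{-1}}(g\circ X^{-1})\big]\circ X .
\]
The weak form of this problem is a bounded bilinear form on $V_\beta\times V_{-\beta}$ whose coefficients are polynomials in $\nu$, $\nabla X$ and $\nabla^2X$. Hence $\cG_\nu^X$ depends smoothly on $(\nu,\nabla X,\langle x\rangle\nabla^2X)\in\L^\infty$.

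For $\Theta\in\C_c^\infty(\IR;[-1,1])$, small $\eps>0$ and a large even integer $n$, define
\[
\nu_\circ(x)=1+\eps\,\Theta(n\ln|x|)+\eps\big(1-\chi(|x|/n)\big)\sin\big(8\ln(|x|/n)\big).
\]
We call the second term the \emph{thin ring} and the third the \emph{outer layers}. The parameters will be chosen in the order $\Theta,\eps,n$.

Let $\cC^j_\beta$ be the space of functions whose scale-invariant $\C^{j,1/2}$-norm on $B(x,\langle x\rangle/2)$ is $O(\langle x\rangle^\beta)$.

\begin{lemma}\label{Gain}
For small $\eps$ there is $\gamma\in(0,1/4)$ such that the following holds for large $n$.
\begin{enumerate}
\item There is $\psi^1=\frac12|x|\phi(\ln|x|)\cos2\vartheta$ such that $u^1=\nabla^\perp\psi^1$ and a pressure $p^1$ solve \eqref{Stokes} with $\nu=\nu_\circ$ and $g=0$. Moreover, $|\nabla u^1|+|p^1|\le C\langle x/n\rangle^{-\gamma}$ with $C$ independent of $n$. With $Q=\nu_\circ(\phi''+3\phi)$, the vector $\Phi=(\phi,\phi',Q,Q'-16\nu_\circ\phi')$ tends to $\e^s(1,1,4,-12)$ locally uniformly in $s=\ln|x|$ as $n\to\infty$.
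\item There is a bounded linear map from even $g\in\cC^4_{-2\gamma}$ to even $\psi\in\cC^6_{2-2\gamma}$ with $\psi(0)=0$ such that $\nabla^\perp\psi$ solves \eqref{Stokes} with $\nu=\nu_\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For radial $\nu$, the dissipation of such a flow is a multiple of
\[
\int\nu\,\big(16|\phi'|^2+|\phi''+3\phi|^2\big)\,\d s .
\]
So \eqref{Stokes} becomes
\[
(\partial_s^2+3)\,\nu\,(\partial_s^2+3)\phi-16(\nu\phi')'=0 .
\]
This is a first-order system for $\Phi$ whose matrix is a smooth function of $\nu$.

For $\nu=1+\eps\sin8s$, it has four simple real Floquet exponents near $\pm1,\pm3$. Put $b(p,q)=(p^2+3)(q^2+3)-16pq$ and insert $\phi=\sum_jc_j\e^{(\alpha+8\ii j)s}$. For the exponent $\alpha$ near $1$, second-order perturbation theory gives, with $p=1+8\ii$,
\[
16(1-\alpha)=\frac{\eps^2}2\operatorname{Re}\frac{b(1,p)^2}{b(p,p)}+O(\eps^3)
=8\eps^2\operatorname{Re}\frac{(p-1)(p-3)}{(p+1)(p+3)}+O(\eps^3).
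\]
The last real part equals $44/85$. Thus $\gamma:=1-\alpha>0$.

The solutions on $s\ge\ln n$ that are $O(\e^{\alpha s})$ form a three-dimensional space. Their Cauchy data at $\ln n$ do not depend on $n$ and, for small $\eps$, do not include those of $\e^{3s}$. The thin ring changes the system only on an interval of length $O(1/n)$. Hence this space contains the solution that equals $\e^s+c\,\e^{3s}$ near $s=-\infty$, for some $c=O(1/n)$. Between the thin ring and the outer layers, its $\e^{3s}$-coefficient is $O(n^{-2})$. This proves (1).

(2) Let $g$ be even, bounded by $1$, and supported where $\langle x\rangle\simeq2^j$. Put $v=\cG_{\nu_\circ}g$. We claim that the $\L^2$-average of $\nabla v$ over $\langle x\rangle\simeq2^i$ is at most $C2^{j-i}$ for $i\ge j$, and at most $C2^{\gamma(j-i)}$ for $i<j$.

The first bound is the energy estimate. For the second, split the stream function into angular modes and look inside the support of $g$.
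\begin{itemize}
\item Mode $0$ is a rigid rotation.
\item Mode $2$ is a combination of $\psi^1$, a second solution that is regular at $0$, and their rotations. These grow exactly like $|x|^{2-\gamma}$ and $|x|^{4+O(\eps)}$, because no nontrivial regular solution has finite energy.
\item For modes $l\ge4$, the indicial roots $\pm l$ and $2\pm l$ of $\Delta^2$ stay away from $[1,2]$. The Mellin transform gives $\|\nabla v/|x|\|_{\L^2}\le C\|g/|x|\|_{\L^2}$ for $\nu=1$. A Neumann series extends this to the radial function $\nu_\circ$.
\end{itemize}
This proves the claim. Now decompose a general $g$ dyadically, sum, and apply interior Schauder estimates.
\end{proof}

\begin{proposition}\label{Wave}
For small $a>0$ there is an even smooth function $\psi\in\cC^6_{2-\gamma}$ with $\psi(0)=0$ and the following properties. It depends smoothly on $a$, and $\psi=a\psi^1+O(a^2)$. With
\[
h=(|x|^2-2\psi)^{1/2},\qquad\nu_0=\nu_\circ(h),\qquad U_0=\nabla^\perp\psi,
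\]
let $\nu_\tau$ and $U_\tau$ be the rotations of $\nu_0$ and $U_0$ by the angle $\tau$. Then, for a pressure $p_\tau$,
\[
\partial_\tau\nu_\tau+U_\tau\cdot\nabla\nu_\tau=0,\qquad-\dv(2\nu_\tau DU_\tau)+\nabla p_\tau=0 .
\]
\end{proposition}

\begin{proof}
The transport equation holds because $U_0-x^\perp=-\frac12\nabla^\perp h^2$. The Stokes equation says that $\nabla^\perp(\psi-a\psi^1)$ solves \eqref{Stokes} with $\nu=\nu_\circ$ and
\[
g=2\big(\nu_\circ(h)-\nu_\circ\big)D\nabla^\perp\psi .
\]
The map $\psi\mapsto g$ is smooth from $\cC^6_{2-\gamma}$ to $\cC^4_{-2\gamma}$ and vanishes to second order at $0$. Apply Lemma~\ref{Gain}(2) and the implicit function theorem. Smoothness in $x$ follows by elliptic regularity.
\end{proof}

This wave has period $\pi$. Its strain is of size $a$ at the center and is $O(|x|^{-\gamma})$ at infinity.

\section{Instability of the rotating wave}

\noindent A perturbation $m$ of the viscosity obeys the linearized equation
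\begin{align}\label{Model}
\partial_\tau m+U_\tau\cdot\nabla m=-\nabla\nu_\tau\cdot\cG_{\nu_\tau}(2mDU_\tau).
\end{align}
Let $S$ be its time-$\pi$ map on $H:=H_1$. We use the norm $(\int m^2(1+h)\,\d x)^{1/2}$, which is preserved by transport. Let $X_\tau$ be the flow of $U_\tau$.

Let $(u^2,p^2)$ be the rotation of $(u^1,p^1)$ by $\pi/4$. Put $\sigma^i=2\nu_\circ Du^i-p^iI$ and
\[
\Sigma=2\nu_\circ\sym(\nabla u^2\nabla u^1-\nabla u^1\nabla u^2)+\sigma^2(\nabla u^1)^\top-\sigma^1(\nabla u^2)^\top .
\]
Let $\Sigma'[m]$ be the variation of $\Sigma$ when $\nu_\circ$ is varied by $m$, and $(u^i,p^i)$ by $\cG_{\nu_\circ}(2mDu^i)$ and its pressure.

\begin{lemma}\label{Average}
We have $X_\pi=\mathrm{id}+a^2W+O(a^3)$. Here $W=\varpi(|x|)x^\perp$ solves \eqref{Stokes} with $\nu=\nu_\circ$ and $g=-\frac\pi4\Sigma$. Moreover,
\[
Sm=(m+a^2K_am)\circ X_\pi^{-1},
\]
where $K_a$ is compact on $H$ and converges in norm, as $a\to0$, to
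\[
Km=-\nabla\nu_\circ\cdot\cG_{\nu_\circ}\big(2mDW-\tfrac\pi4\Sigma'[m]\big).
\]
\end{lemma}

\begin{proof}
We have $X_\tau=\mathrm{id}+aX^1_\tau+O(a^2)$ with
\[
X^1_\tau=\tfrac12\sin2\tau\,u^1+\tfrac12(1-\cos2\tau)u^2 .
\]
So $X_\pi=\mathrm{id}+a^2W+O(a^3)$. The field $W$ is the sum of a time average over rotations and of $\frac\pi4(u^1\cdot\nabla u^2-u^2\cdot\nabla u^1)$. It is therefore solenoidal and rotation invariant.

In Lagrangian coordinates, the Stokes equation reads
\begin{align}\label{Lagr}
\dv\Big[\Big(2\nu_0\sym\big(\nabla\dot X(\nabla X)^{-1}\big)-pI\Big)(\nabla X)^{-\top}\Big]=0 .
\end{align}
Up to $O(a^3)$, the bracket equals
\[
2\nu_0D\dot X-pI-a^2\Big[2\nu_\circ\sym(\nabla\dot X^1\nabla X^1)+(\cos2\tau\,\sigma^1+\sin2\tau\,\sigma^2)(\nabla X^1)^\top\Big].
\]
Integrating over $(0,\pi)$ gives the equation for $W$.

The solution of \eqref{Model} with datum $m$ is $(m-\xi\cdot\nabla\nu_0)\circ X_\tau^{-1}$, where
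\[
\dot\xi=\cG^{X_\tau}_{\nu_0}\big(2(m-\xi\cdot\nabla\nu_0)\,DU_\tau\circ X_\tau\big),\qquad\xi(0)=0 .
\]
Since $DU_\tau=O(\langle x\rangle^{-\gamma})$, this is a linear differential equation in $V_{1+\gamma}$. Its coefficients are $O(a)$ and twice continuously differentiable in $a$. The term of order $a$ has mean zero in $\tau$. Hence the maps $m\mapsto a^{-2}\xi(\pi)$ converge in norm. The map $\xi\mapsto\xi\cdot\nabla\nu_0$ is compact from $V_{1+\gamma}$ to $H$.

To identify the limit, let $m\in\C_c^\infty$. The field $\nabla X\,\xi$ is the variation of the flow. It solves the linearization of \eqref{Lagr} in which $\nu_0$ is varied by $m$. Expanding and integrating as before gives the linearization of the equation for $W$, which is the formula for $K$.
\end{proof}

\begin{lemma}\label{Ring}
One can choose $\Theta$, then any small $\eps$, and then any large even $n$, such that $-W\cdot\nabla+K$ has an eigenvalue with positive real part and an even eigenfunction.
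\end{lemma}

\begin{proof}
In a positively oriented orthonormal frame, let $(e_1,e_2)$ and $(f_1,f_2)$ be the first rows of $Du^1$ and $Du^2$. Let $\omega^i$ be the vorticities. Multiplying out gives $\Sigma=\left(\begin{smallmatrix}t_1&t_2-t_3\\t_2+t_3&-t_1\end{smallmatrix}\right)$, where
\begin{align*}
t_1&=\nu(\omega^1f_2-\omega^2e_2)-p^2e_1+p^1f_1,\\
t_2&=-\nu(\omega^1f_1-\omega^2e_1)-p^2e_2+p^1f_2,\\
t_3&=4\nu(e_1f_2-e_2f_1)+\tfrac12(p^2\omega^1-p^1\omega^2).
\end{align*}

\emph{Step 1: Reduction to a flat laminate.}
Blow up by the factor $n$ at a point of the unit circle, with tangential coordinate $x$ and normal coordinate $y$. Then $\nu_\circ$ tends to $\nu=1+\eps\Theta(y)$. An orthogonal change of the pair $(u^1,u^2)$ changes $\Sigma$ at most by a sign. After such a change, Lemma~\ref{Gain}(1) gives the limits
\begin{align}\label{Flat}
\begin{aligned}
e&=(1,0),&\omega^1&=0,&p^1&=2-2\nu,\\
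f&=(0,1/\nu),&\omega^2&=2-2/\nu,&p^2&=0 .
\end{aligned}
\end{align}
In the limit, $t_3-t_2=4$ everywhere, and $t_3=4$ off the ring.

Use this frame at every point, and integrate the angular component of the equation for $W$ from the origin. Up to a sign, this gives
\[
\nu_\circ\,r\varpi'(r)=\frac\pi4\Big(t_3-t_2-\frac2{r^2}\int_0^rt_3(r')\,r'\,\d r'\Big).
\]
So $DW$ is bounded uniformly in $n$. On the thin ring, both $DW$ and $n(\varpi-\varpi(1))$ tend to $0$ uniformly.

Restrict $-W\cdot\nabla+K+\ii n\varpi(1)$ to the invariant subspace of functions $m(r)\e^{\ii n\vartheta}$ supported in the thin ring and the outer layers. The field $\cG_{\nu_\circ}(\cdots)$ in the formula for $K$ is bounded in $V_1$, uniformly in $n$, and has angular mode $n$. Its quotient by $|x|$ is therefore $O(1/n)$ in $H$. Since $|\nabla\nu_\circ|\le Cn$ on the thin ring and $|\nabla\nu_\circ|\le C/|x|$ on the outer layers, the operator has the block form
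\[
\begin{pmatrix}K^\flat+o(1)&O(1)\\O(1/n)&\text{skew-adjoint}+O(1/n)\end{pmatrix}.
\]
Here $K^\flat$ is given by the same formula as $K$, for the laminate \eqref{Flat} with $W=0$, and acts on functions $m(y)\e^{\pm\ii x}$.

To justify the $o(1)$, take a weakly convergent sequence of rescaled profiles $m$. The rescaled velocity gradients and pressures are bounded in $\L^2(\d y)$. Their weak limits solve the flat problems, which have unique solutions. The velocities converge strongly by Rellich's theorem. This gives convergence in norm.

By the Schur complement, an eigenvalue of the compact operator $K^\flat$ with positive real part persists for large $n$. It remains to find one.

\emph{Step 2: Expansion of $K^\flat$.}
We drop the additive constants $2$ in \eqref{Flat}. They contribute to $\Sigma$ multiples of $(\nabla u^2)^\top$ and of a constant matrix times $\sigma^1$, whose variations are divergence free.

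Let $\varphi^i$ be the stream functions of the variations of $u^i$. Let $A^i$ be the Airy functions of the variations of $\sigma^i$, so that these have entries $A^i_{yy},-A^i_{xy},A^i_{xx}$. With $\Box=\partial_x^2-\partial_y^2$,
\begin{align*}
\Box A^1&=4\nu\varphi^1_{xy}-4m,&A^1_{xy}&=-\nu\Box\varphi^1,\\
\Box A^2&=4\nu\varphi^2_{xy},&A^2_{xy}&=-\nu\Box\varphi^2-2m/\nu .
\end{align*}
Put $Y=2\varphi^1+A^2$ and $Z=2\nu\varphi^2-A^1/\nu$. The variations of $t_1,t_2,t_3$ are
\[
Y_{xx},\qquad Z_{xx}+2Y_{xy},\qquad Z_{xx}-Y_{xy}.
\]
Since $\curl\dv\Sigma=\Box t_2-2\partial_{xy}t_1+\Delta t_3$, we obtain
\[
\curl\dv\Sigma'[m]=2Z_{xxxx}-Y_{xxxy}-3Y_{xyyy}.
\]
The four relations above also give
\[
\Box Y=4\nu\varphi^2_{xy}-2A^1_{xy}/\nu,\qquad2Y_{xy}=\Box A^1/\nu-2\nu\Box\varphi^2 .
\]
For $\eps=0$, these force $Y=Z=0$. Then $A^1=2\varphi$, where $\varphi:=\varphi^2|_{\eps=0}=-2\Box\Delta^{-2}m$. Hence, up to $O(\eps^2)$,
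\[
\Box Y-2Z_{xy}=-8\eps\Theta'\varphi_x,\qquad
\Box Z+2Y_{xy}=-4\eps\big((\Theta'\varphi)_y+\Theta'\varphi_y\big).
\]
Solve for $Y$ and $Z$ by means of $\Box^2+4\partial_{xy}^2=\Delta^2$, and use $\partial_x^2=-1$. To leading order, the stream function $\Psi$ of $-\cG_\nu\Sigma'[m]$ satisfies
\[
(1-\partial_y^2)^3\Psi=8\eps\big[(1+3\partial_y^2)(\Theta'\varphi_y)-4\partial_y(\Theta'\varphi)\big].
\]
The kernel of $(1-\partial_y^2)^{-3}$ is $\frac1{16}(3+3|y|+y^2)\e^{-|y|}$, and $\varphi=(|y|\e^{-|y|})*m$. Therefore $K^\flat=\pm\frac\pi4\ii\eps^2B+O(\eps^3)$ in norm, where $B$ has the real kernel
\[
B(y,y'')=\Theta'(y)\int\Theta'(y')\,J(y-y',y'-y'')\,\d y'
\]
and
\[
J(p,q)=2\big[p(1+|p|)|q|+p^2\sgn(q)(1-|q|)\big]\e^{-|p|-|q|}.
\]

\emph{Step 3: Choice of $\Theta$.}
It suffices to arrange $\tr B^2<0$. Then, by Lidskii's theorem, $B$ has a pair of non-real eigenvalues, and $K^\flat$ is unstable for small $\eps$.

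Let $\Theta'$ be a mollification of
\[
\delta_0+t\delta_{d}+t\delta_{-d}-(1+2t)\delta_R,\qquad d=\tfrac12 .
\]
Let the mollification width tend to $0$, and then let $R\to\infty$. The function $J$ vanishes for $p=0$, and its jump at $q=0$ averages to zero. So $\tr B^2$ tends to $\sum B_{ij}B_{ji}$, where
\[
B_{ij}=\theta_i\sum_{l\ne i,j}\theta_lJ(y_i-y_l,y_l-y_j),
\]
with $y_0=0$, $y_\pm=\pm d$, $\theta_0=1$ and $\theta_\pm=t$. We have $B_{00}=0$ and $B_{0\pm}B_{\pm0}=O(t^3)$. Moreover,
\[
B_{\pm\pm}=\pm4td^3\e^{-2d}+O(t^2),\qquad B_{\pm\mp}=\pm4td^2\e^{-2d}.
\]
The sum is $32t^2\e^{-4d}(d^6-d^4)+O(t^3)$, which is negative for small $t>0$. Finally, rescale $\Theta$ so that $|\Theta|\le1$.
\end{proof}

\begin{proposition}\label{Unstable}
For small $a>0$, the operator $S$ has an eigenvalue of modulus greater than $1$ with an even eigenfunction.
\end{proposition}

\begin{proof}
We work with even functions. Let $U_am=m\circ X_\pi$, which is an isometry. For $\operatorname{Re}\lambda>0$, put $T_a(\lambda)=a^2(\e^{a^2\lambda}U_a-1)^{-1}$. Then $Sm=\e^{a^2\lambda}m$ is equivalent to $m=T_a(\lambda)K_am$.

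The operators $T_a(\lambda)$ are locally uniformly bounded, and $a^{-2}(U_a-1)\to W\cdot\nabla$ on $\C_c^\infty$. Hence $T_a(\lambda)\to(\lambda+W\cdot\nabla)^{-1}$ strongly. As $K$ is compact,
\[
T_a(\lambda)K_a\to(\lambda+W\cdot\nabla)^{-1}K
\]
in norm, locally uniformly in $\lambda$. By the analytic Fredholm theorem and the operator version of Rouch\'e's theorem, the eigenvalue of Lemma~\ref{Ring} persists.
\end{proof}

From now on, $\Theta$, $\eps$, $n$ and $a$ are fixed. The operator $S$ is a compact perturbation of an invertible isometry. So there are $1<\lambda_0<\lambda<\lambda_1$ such that the annulus $\lambda_0\le|z|\le\lambda_1$ contains no spectrum and the above eigenvalue lies outside it. Let $P$ be the spectral projection for $|z|>\lambda_1$. It has finite rank.

The next lemma lets us excite the instability by a translation of the wave.

\begin{lemma}\label{Write}
Let $\ell=\ln\varrho(\nu_0)$. There are $b\in\IR^2$, $\pi_2\in\C_c^\infty(\IR^2)$ and a bounded, compactly supported $g_*$ with $\dv g_*=(b\cdot\nabla\ell)\nabla\pi_2$, such that $m_*:=\nabla\nu_0\cdot\cG_{\nu_0}g_*$ satisfies $Pm_*\ne0$.
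\end{lemma}

\begin{proof}
If $\pi_2$ is odd, then $(b\cdot\nabla\ell)\nabla\pi_2$ has mean zero, so $g_*$ exists. Suppose that $Pm_*=0$ for all $b$ and all odd $\pi_2$.

Let $\zeta$ be an even element of the range of $P^*$. Let $z\in V_{-1}$ be the odd solution of
\[
-\dv(2\nu_0Dz)+\nabla q=\zeta\nabla\nu_0 .
\]
By duality, $\int(b\cdot\nabla\ell)\nabla\pi_2\cdot z=0$ for odd $\pi_2$. For even $\pi_2$ this holds by parity. Thus $z\cdot\nabla\nabla\ell=0$.

Each component of $A=\{\nabla\nu_0\ne0\}$ is an annulus. As $a$ is small, $h$ and $\alpha=\arg\nabla h$ are coordinates on it. From $z\cdot\nabla\alpha=0$ we get $z=c(\alpha)\nabla^\perp\alpha$. On each arc $\{\alpha=\text{const}\}$, the function $|\nabla\ell|$ is positive and vanishes at the ends. So $z\cdot\nabla|\nabla\ell|=0$ forces $c=0$. Hence $z=0$ on $A$.

In the rotating frame, \eqref{Model} is autonomous. Its adjoint is a transport equation with source $2DU_0:Dz$, and it leaves the even part of the range of $P^*$ invariant. Thus $\zeta1_A$ is merely transported. All eigenvalues on this space have modulus greater than $1$, so $\zeta1_A=0$. Then $z=0$, so $\zeta$ itself is merely transported, and $\zeta=0$. This contradicts Proposition~\ref{Unstable}.
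\end{proof}

\section{A chain of amplifiers}

\noindent For $k\ge k_0$, with $k_0$ large, put
\[
L_k=\e^{\ln^2k},\quad r_k=k^{-6}/L_k,\quad\omega_k=k^3,\quad x_k=(k^{-4},0),\quad O_k=B(x_k,3k^{-6}).
\]
The discs $O_k$ are disjoint and lie at distance $\simeq k^{-5}$ from their neighbors. We usually omit the index $k$. Constants $C$ do not depend on $k$. Powers of $k$ and of $1/r$ are bounded by $L^C=\e^{o(\sqrt k)}$.

We will often use the logarithmic Hardy inequality
\begin{align}\label{Hardy}
\Big\|\frac{\xi}{\max\{|x-x_k|,r\}}\Big\|_{\L^2(\Omega)}\le C\ln^2k\,\|\nabla\xi\|_{\L^2}\qquad(\xi\in\H^1_0(\Omega)).
\end{align}

Truncate the wave by setting
\[
U^k_0=\nabla^\perp\big(\chi(|x|/L)\psi\big),\qquad\nu^k_0=1+\chi(4h/L)(\nu_0-1),
\]
and rotate these as before. The transport equation still holds. With a cut-off pressure, the Stokes equation holds up to an error $F^k_\tau$. This error is supported in $L/3\le|x|\le3L$, and $|F^k_\tau|+L|\nabla F^k_\tau|\le CL^{-1-\gamma}$.

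Let $\nu_*=\nu_0^k((x-x_k)/r_k)$ on $O_k$, and $\nu_*=1$ elsewhere. Then $\rho_*=\varrho(\nu_*)$ satisfies Theorem~\ref{Main}(1) if $\eps$ is small.

Our \emph{background solutions} $(\bar\rho,\bar u)$ of \eqref{NS}, with viscosity $\bar\nu$, are concatenations of two kinds of episodes. Both begin and end in the state $(\rho_*,0)$. We write $D_t=\partial_t+\bar u\cdot\nabla$.
\begin{itemize}
\item A \emph{drive of $O_k$ with $N$ periods} is given by
\[
\bar u=\omega r\,\tau'(\omega t)\,U^k_{\tau(\omega t)}\Big(\frac{x-x_k}r\Big),\qquad
f=D_t\bar u+\frac{\omega\,\tau'}{r\bar\rho}F^k_\tau ,
\]
with $\bar\nu=\nu^k_\tau((x-x_k)/r)$ on $O_k$ and $\bar\nu=\nu_*$ elsewhere. Here $\tau$ increases from $0$ to $N\pi$. We have $\tau'=1$ except in the first and the last period, where $\tau'$ is switched on and off smoothly in a fixed way.
\item A \emph{pulse} is given by $\bar u=0$ and $f=\nabla\bar\pi/\rho_*$, with $\bar\pi\in\C_c^\infty(O_k\cup O_{k-1})$.
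\end{itemize}
During a drive, $|\nabla D_t\bar u|\le C\omega^2\langle(x-x_k)/r\rangle^{-\gamma}$. Hence
\begin{align}\label{Small}
\|f\|_{\W^{1,p}}+\|\bar u\|_{\W^{1,p}}\le C_p\,k^C(L^{-\gamma}+L^{-1/p})\to0\qquad(k\to\infty).
\end{align}

The linearization of \eqref{NS} about a background solution is
\begin{align}\label{Lin}
\begin{aligned}
D_tm&=-v\cdot\nabla\bar\nu,\\
\bar\rho(D_tv+v\cdot\nabla\bar u)-\dv(2\bar\nu Dv)+\nabla q&=\dv(2mD\bar u)+\varrho'(\bar\nu)\,m\,(f-D_t\bar u),
\end{aligned}
\end{align}
with $v$ solenoidal and $v=0$ on $\partial\Omega$. Only the values of $m$ on the discs being driven or pulsed enter the second equation.

In the \emph{units of $O_k$}, the origin is $x_k$, the unit of length is $r$, and the unit of time is $1/\omega$. The inertial terms then carry the factor $\mathsf R=\omega r^2\le L^{-2}$.

Consider a drive in these units. Define $\|m\|_H$ by integration over $O_k$, with $\psi$ replaced by its truncation in the weight. Split $m=m^1+m^2$, where $m^1$ is the part in the material region $h<L/5$.

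Let $\tilde v$ arise from $\tau'\cG_{\nu_\tau}(2m^1DU_\tau)$ as follows: subtract from its stream function the mean over $L/4<|x|<3L/8$, and multiply by $\chi(8|x|/L)$. Put
\[
e=v-\tilde v,\qquad\theta=L^{-1/2-\gamma/3},\qquad E=L^{1/2+\gamma/6}\,\mathsf R^{1/2}\|\bar\rho^{1/2}e\|_{\L^2}.
\]

Choose an equivalent norm $|\cdot|$ on $H$ in which $S$ expands the range of $P$ by more than $\lambda_1$, and has norm less than $\lambda_0$ on its kernel. After $j$ periods, let
\[
z_j=|Pm^1|,\qquad y_j=|(1-P)m^1|+\|m^2\|_H+E .
\]
Fix $\kappa>0$ with $|Pm_*|>\kappa|(1-P)m_*|$.

\begin{lemma}\label{Cone}
For large $k$, every solution of \eqref{Lin} satisfies, during a drive,
\begin{align}\label{Rem}
\frac{\d}{\d t}\,\mathsf R\int\bar\rho|e|^2+\|\nabla e\|_{\L^2}^2\le C\theta^2\|m\|_H^2 .
\end{align}
Within the period that starts at $j$, we have $\|m\|_H+E\le C(z_j+y_j)$. Moreover:
\begin{enumerate}
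\item If $z_j\ge\kappa y_j$, then $z_{j+1}\ge\kappa y_{j+1}$ and $z_{j+1}\ge\lambda_1z_j$.
\item If $z_j<\kappa y_j$, then $y_{j+1}\le\lambda_0y_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\cG_{\nu_\tau}(2m^1DU_\tau)$ is bounded in $V_{1+\gamma}$ by $C\|m\|_H$. By the smooth dependence of $\cG^X$ on $X$, its material derivative obeys the same weighted bounds with $C(\|m\|_H+\|D_tm\|_H)$. By \eqref{Hardy},
\begin{align}\label{eH}
\|e\cdot\nabla\bar\nu\|_H\le CL^{1/2}\ln^2k\,\|\nabla e\|_{\L^2}.
\end{align}

Test the equation for $e$ with $e$. By \eqref{Hardy}, each of the following terms is at most $C\ln^2k\,\|\nabla e\|_{\L^2}$ times the stated bound.
\begin{itemize}
\item The cut-off errors live where $|x|\simeq L$. The bound is $L^{-1/2-\gamma/2}\|m\|_H$.
\item The sources containing $m^2$ or $F^k_\tau$ also live where $|x|\simeq L$. The bound is $L^{-1/2-\gamma}\|m\|_H$.
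\item For the inertial terms containing $\tilde v$, the bound is $\mathsf RL^{3/2-\gamma/2}(\|m\|_H+\|D_tm\|_H)$.
\end{itemize}
Here $\|D_tm\|_H\le C\|m\|_H+\|e\cdot\nabla\bar\nu\|_H$. By \eqref{eH}, the contribution of the last term is $o(1)\|\nabla e\|^2_{\L^2}$. Also $\mathsf R\int|\nabla\bar u||e|^2=o(1)\|\nabla e\|^2_{\L^2}$. This proves \eqref{Rem}.

Together, \eqref{Rem}, \eqref{eH} and Gronwall's inequality give the bound within a period. They also show that, over a period,
\[
\int\|e\cdot\nabla\bar\nu\|_H\,\d t=o(1)(z_j+y_j),
\]
and that $E$ increases by at most the same amount.

On $h\ge L/5$, the right-hand side of \eqref{Model} is $O(L^{-\gamma/2})\|m\|_H$, and so is $\tilde v\cdot\nabla\bar\nu$. Hence, up to errors $o(1)(z_j+y_j)$, one period maps $m^1$ to $Sm^1$ and does not increase $\|m^2\|_H+E$. Statements (1) and (2) follow.
\end{proof}

To pass a perturbation from $O_k$ to $O_{k-1}$, we use the resolvent of the generalized Stokes operator. We work in the units of $O_{k-1}$. They differ from those of $O_k$ by factors tending to $1$.

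Let $\xi=Gg$ be the solenoidal solution, with zero boundary values, of
\[
\mathsf R\rho_*\xi-\dv(2\nu_*D\xi)+\nabla q=g .
\]
Put $\|\xi\|_G^2=\int\mathsf R\rho_*|\xi|^2+2\nu_*|D\xi|^2$.

\begin{lemma}\label{Green}
Let $B_0$ and $B_1$ be discs of fixed radius around the centers of $O_{k-1}$ and $O_k$. There is a symmetric matrix $M\ge C^{-1}\ln k$ such that every $g\in\L^2(B_1)$ satisfies
\[
\Big|Gg(0)-M\!\int g\Big|+L^{3/4}\sup_{B_0}|Gg-Gg(0)|\le C\sqrt{\ln k}\,\|g\|_{\L^1}.
\]
\end{lemma}

\begin{proof}
Let $d\ge L$ be the distance between the centers. Let $\varphi$ be the normalized indicator function of $B'=B(0,d/4)$. Define $M$ by $Mb=\int\varphi\,G(b\varphi)$.

Averages of $\xi$ over discs of radius $\simeq d$ are at most $C\sqrt{\ln k}\,\|\xi\|_G$. Conversely, since $\mathsf Rd^2\simeq k^{-7}$, a logarithmic cut-off of a linear stream function gives, for each unit vector $b$, a solenoidal $\xi$ that equals $b$ on $B'$ and has $\|\xi\|_G^2\le C/\ln k$. Hence $M\simeq\ln k$ and $\|G(b\varphi)\|_G\le C\sqrt{\ln k}$.

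Since $\nu_*$ is close to $1$, the interior $\W^{1,8}$-estimate holds. If $\xi=Gg'$, then on every disc of radius $\simeq d$,
\[
d^{3/4}[\xi]_{\C^{3/4}}\le C\big(\|\nabla\xi\|_{\L^2}+\mathsf R^{1/2}\|\xi\|_{\L^2}+d\,\|g'\|_{\L^2}\big),
\]
where the norms on the right are taken over a slightly larger disc.

We apply this three times. First, $G(b\varphi)=Mb+O(\sqrt{\ln k})$ on $B_1$. By the symmetry of $G$,
\[
\int\varphi\,Gg=M\!\int g+O\big(\sqrt{\ln k}\,\|g\|_{\L^1}\big).
\]
Second, if $g'$ is supported in $B(0,d/2)$ and $\|Gg'\|_G\le C$, then $|Gg'|\le C\sqrt{\ln k}$ on $B_1$. By duality, the energy norm of $Gg$ on $B(0,d/2)$ is at most $C\sqrt{\ln k}\,\|g\|_{\L^1}$. Third, apply the estimate to $Gg$ on $B'$. This gives the claim.
\end{proof}

Put $\eta_k=\e^{-k^2}$ and $N_k=\lceil\sqrt k\rceil$. Let $I_k$ denote the first $N_k$ periods of a drive of $O_k$. We call a state $(m,v)$ \emph{$k$-active} if the solution of \eqref{Lin} that starts from it satisfies
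\begin{align}\label{Active}
\|v\|_{\L^2(I_k\times\Omega)}\ge\lambda^{N_k}\eta_{k+1}.
\end{align}

\begin{proposition}\label{Step}
There is $C_0$ such that the following holds for every $C_1$ and all large $k$. Let $(m,v)$ be $k$-active, with
\[
\|m\|_{\L^2(O_k\cup O_{k-1})}+\|v\|_{\L^2}\le L^{C_1}\eta_{k+1}.
\]
Then there are a drive of $O_k$ with at most $C_0k$ periods and a subsequent pulse of duration at most $C_0k/\omega$ with these properties.
\begin{enumerate}
\item Over these two episodes, the solution of \eqref{Lin} satisfies $\|v\|_{\L^2_{t,x}}\le L^{C_0}\eta_k$.
\item Its final state satisfies \eqref{Active} for $k-1$, even with an extra factor $2$ on the right.
\end{enumerate}
The pressure of the pulse lies in a bounded subset of a finite-dimensional space that depends only on $k$. Its force satisfies $\|f\|_{\W^{1,\infty}}\le r$.
\end{proposition}

\begin{proof}
\emph{Step 1: The drive.}
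Suppose that $z_j<\kappa y_j$ for all $j\le N_k$. Then Lemma~\ref{Cone} bounds the left-hand side of \eqref{Active} by $L^C\lambda_0^{N_k}\eta_{k+1}$, which is impossible. So $z_j\ge\kappa y_j$ for $j\ge N_k$. The same comparison gives
\[
\eta_{k+1}\le z_{N_k}\le\e^{C\sqrt k}\eta_{k+1}.
\]
From then on, $z_j$ grows by a factor in $[\lambda_1,C]$ per period. Since $\eta_k=\e^{2k+1}\eta_{k+1}$, we can end the drive after $N\le Ck$ periods with $\eta_k\le z_N\le C\eta_k$.

Divide the solution by $\eta_k$. Call a quantity \emph{negligible} if it is at most $k^C\theta$. We have $\sum_j(z_j+y_j)^2\le C$, and the initial state is $O(\e^{-k})$. Let $(m_0,v_0)$ be the state at the end of the drive, where $v_0=e$. By \eqref{Rem} and \eqref{Hardy}, both $\mathsf R^{1/2}\|v_0\|_{\L^2}$ and $\|m_0\|_{\L^2(O_{k-1})}$ are negligible.

\emph{Step 2: Choice of a pressure on $O_k$.}
Let $\beta=\varrho'(\nu_*)/\rho_*$. On $O_k$, the function $m_0^1$ lies in the weakly compact set
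\[
\{m\in H:\|m\|_H\le C,\ |Pm|\ge1\}.
\]
For each $m$ in this set, the map $\pi\mapsto\int\beta m\nabla\pi$ sends $\C_c^\infty$ onto $\IR^2$. Indeed, a nonzero $\L^2$-function cannot be constant in one direction.

By compactness, this map has uniformly bounded right inverses with values in one fixed finite-dimensional space of test functions. Apply Lemma~\ref{Green} to $g=\beta m_0\nabla\pi$. For large $k$, we find $\pi_1$ in a bounded subset of that space such that
\begin{align}\label{Transl}
G(\beta m_0\nabla\pi_1)=b+O(L^{-3/4})
\end{align}
on the support of $\pi_2$. Here $b$ and $\pi_2$ are those of Lemma~\ref{Write}, placed in $O_{k-1}$.

\emph{Step 3: A combination of pulses.}
Consider the four pulses with
\[
\bar\pi=\alpha_1\pi_1+\alpha_2\pi_2,\qquad\alpha_i\in\{0,\alpha\},\qquad\alpha=r^{10}.
\]
During each of them, the state is at most $L^C$ for $t\le k$, and at most $L^C\e^{t/2}$ for all $t$. This follows from the energy estimate and the smallness of $\alpha$. The Laplace transform $(\hat m,\hat v)=\int_0^\infty\e^{-t}(m,v)\,\d t$ solves
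\[
\hat m=m_0-\hat v\cdot\nabla\nu_*,\qquad\hat v=G(\mathsf R\rho_*v_0+\beta\hat m\nabla\bar\pi).
\]
Expand this in $\alpha_1,\alpha_2$. By \eqref{Hardy}, the series converges with ratio at most $k^C\alpha$.

Let $(\check m,\check v)$ be the mixed second difference of the four transforms, divided by $\alpha^2$. Then $\check m=-\check v\cdot\nabla\nu_*$. Up to terms that are negligible in $\|\cdot\|_G$, the field $\check v$ equals
\[
-G\Big(\beta\big[\nabla\nu_*\cdot G(\beta m_0\nabla\pi_1)\big]\nabla\pi_2\Big).
\]
The term with $\pi_1$ and $\pi_2$ interchanged and the terms containing $v_0$ are negligible by Step 1. By \eqref{Transl}, $\check v$ equals $-G(\dv g_*)$ up to a negligible term.

As in the proof of \eqref{Rem}, $G(\dv g_*)$ differs negligibly from the cut-off of $\cG_{\nu_0}g_*$. The $\L^2$-norm of this cut-off, multiplied by $\mathsf R^{1/2}$, is negligible too.

A field that is negligible in $\|\cdot\|_G$ contributes $o(1)$ to both $\|m\|_H$ and $E$, because $k^C\theta L^{1/2+\gamma/6}\to0$. So, as an initial state for a drive of $O_{k-1}$, the pair $(\check m,\check v)$ has
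\[
m^1\to m_*\ \text{ in }H,\qquad\|m^2\|_H+E\to0 .
\]
This remains true if the Laplace integrals are cut off at $t=k$. In particular, $z_0\ge\kappa y_0$ and $z_0\ge1/C$.

\emph{Step 4: Selection of one pulse.}
By Lemma~\ref{Cone}, a drive of $O_{k-1}$ starting from this state reaches $\|m\|_H\ge C^{-1}\lambda_1^{N_{k-1}}$. The first equation of \eqref{Lin} then gives
\[
\|v\|_{\L^2(I_{k-1}\times\Omega)}\ge L^{-C}\lambda_1^{N_{k-1}}.
\]
The state is a superposition, of total weight at most $4\alpha^{-2}\le L^C$, of the states reached by the four pulses at times $t\le k$. By linearity, one of those states satisfies the same lower bound with a larger $C$. Since $\lambda_1>\lambda$, this proves (2). Statement (1) follows from the upper bounds in Steps 1 and 3.
\end{proof}

\section{Proof of Theorem~\ref{Main}}

\noindent Let $(\rho,u)$ be a weak solution with the same force as a background solution. Assume that $\rho$ takes values near $\rho^*$. Put $m=\mu(\rho)-\bar\nu$, $v=u-\bar u$, and
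\[
\cN(t)=\|m(0)\|_{\L^2}+\sup_{t'\le t}\|v(t')\|_{\L^2}+\|\nabla v\|_{\L^2((0,t)\times\Omega)}.
\]

Let $[t_0,t_1]$ consist of a drive and a pulse as in Proposition~\ref{Step}. Let $[t_1,t_2]$ consist of the first $N_{k-1}$ periods of a drive of $O_{k-1}$. We compare two velocities on $[t_0,t_2]$.
\begin{itemize}
\item $v'$ solves \eqref{Lin} with the data $(m,v)(t_0)$.
\item $v''$ equals $v$ up to $t_1$, and then solves \eqref{Lin} with the data $(m,v)(t_1)$.
\end{itemize}

\begin{lemma}\label{Nonlin}
Suppose that the energy inequality holds from $t_0$ on and that $\cN(t_0)\le1$. Then $\|m(t)\|_{\L^2(O_j)}\le j\,\cN(t)$ for all $j\ge k_0$, and
\begin{align}
\cN(t_1)&\le L^C\big(\cN(t_0)+\|v\|_{\L^2((t_0,t_1)\times\Omega)}\big),\label{N1}\\
\|v'-v''\|_{\L^2((t_0,t_2)\times\Omega)}&\le\e^{Ck\ln^2k}\,\cN(t_0)^{5/4}.\label{N2}
\end{align}
\end{lemma}

\begin{proof}
Subtracting the equations gives
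\begin{align*}
\partial_tm+\dv(um)&=-v\cdot\nabla\bar\nu,\\
\partial_t(\rho v)+\dv(\rho v\otimes u)+\rho v\cdot\nabla\bar u-\dv(2\mu(\rho)Dv)+\nabla q&=\dv(2mD\bar u)+(\rho-\bar\rho)(f-D_t\bar u).
\end{align*}
Since $\nabla\bar\nu$ is bounded in $\L^{3/2}$, we have $\|m\|_{\L^1}\le C\cN$. As $|m|\le1$, it follows that $\|m\|_{\L^4}\le C\cN^{1/4}$.

Let $\chi_j$ be a cut-off that equals $1$ on $O_j$ and is supported in $B(x_j,4j^{-6})$. Then $\bar u\cdot\nabla\chi_j=0$. By $|m|\le1$ and \eqref{Hardy},
\[
\frac{\d}{\d t}\|\chi_jm\|_{\L^2}\le C\min\big\{\ln^2j\,\|\nabla v\|_{\L^2},\ r_j^{-1}\|v\|_{\L^2}\big\}.
\]
This gives the first claim.

Put $M=\|\chi_km\|^2_{\L^2}+\|\chi_{k-1}m\|_{\L^2}^2$. Combining the energy inequality with the weak formulation tested by the smooth field $\bar u$ gives, in integrated form,
\[
\frac{\d}{\d t}\int\rho|v|^2+\|\nabla v\|_{\L^2}^2\le C\omega\|v\|_{\L^2}^2+C\omega^2M .
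\]
This yields \eqref{N1}. Now apply Gronwall's inequality to $\int\rho|v|^2+\omega M/\ln^2k$. Its growth rate is at most $C\omega\ln^2k$, and $t_2-t_0\le Ck/\omega$. So $\cN(t_1)\le\Lambda\,\cN(t_0)$, where $\Lambda$ denotes any quantity of the form $\e^{Ck\ln^2k}$. The same estimate holds for \eqref{Lin}.

To prove \eqref{N2}, let $\|g\|_{\L^2_{t,x}}\le1$. Let $(\zeta,w)$ solve the adjoint system
\begin{align*}
-D_t\zeta&=-2D\bar u:Dw+\varrho'(\bar\nu)(f-D_t\bar u)\cdot w,\\
-\bar\rho D_tw+\bar\rho(\nabla\bar u)^\top w-\dv(2\bar\nu Dw)+\nabla q&=g-\zeta\nabla\bar\nu,
\end{align*}
with $w$ solenoidal, $w=0$ on $\partial\Omega$, and zero data at $t_2$. The function $\zeta$ is supported in the closure of $O_k\cup O_{k-1}$. The following norms are all at most $\Lambda$.
\begin{itemize}
\item Those of $\zeta$ in $\L^\infty_t\L^2_x$ and of $w$ in $\L^2_t\H^1_x$, by duality and the energy estimate.
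\item Those of $\partial_tw$ in $\L^2_{t,x}$ and of $w$ in $\L^\infty_t\H^1_x$, by testing with $\partial_tw$ and using $|\partial_t\bar\nu|\le C\omega$.
\item That of $\nabla w$ in $\L^2_t\L^4_x$, by the stationary $\W^{1,4}$-estimate for viscosities close to $1$.
\item That of $\nabla\zeta$ in $\L^\infty_t\L^2_x$, by interior $\H^2$-regularity of $w$ near the two discs and by $\int\|\nabla\bar u\|_{\L^\infty}\d t\le Ck$.
\end{itemize}

Test the equations for $(m,v)$ on $[t_0,t_1]$, and those for the two linear solutions, with $(\zeta,w)$. The linear terms cancel. What remains of $\iint(v'-v'')\cdot g$ is bounded by $L^C$ times the integral over $(t_0,t_1)\times\Omega$ of
\begin{align*}
&|m||v|\big(|\nabla\zeta|+|\partial_tw|+|\nabla w|+|w|\big)+|v|^2|\nabla w|\\
&\qquad+|m||\nabla v||\nabla w|+1_{O_k\cup O_{k-1}}m^2|w|,
\end{align*}
plus $C\int|m||v||w|\,\d x$ at the times $t_0$ and $t_1$. Use H\"older's inequality with $\|m\|_{\L^4}\le C\cN^{1/4}$, $\|m\|_{\L^2(O_j)}\le j\,\cN$ and $\|v\|_{\L^4_{t,x}}\le C\cN$. Each term is then at most $\Lambda\,\cN(t_0)^{5/4}$.
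\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Fix $j>k_0+1$. We construct a background solution and a weak solution with the same force, passing through the discs $O_j,O_{j-1},\dots,O_{k_0+1}$ in this order.

The weak solution starts at rest with viscosity $\nu_*+\eta_{j+1}m_\circ((x-x_j)/r_j)$. Here $m_\circ\in\C_c^\infty$ is fixed and so close to $m_*$ that $|Pm_\circ|>\kappa|(1-P)m_\circ|$. By Lemma~\ref{Cone}, and as in Step 4 above, this state is $j$-active. Moreover, $\cN(0)\le C\eta_{j+1}$.

Suppose that at a time $t_0$ the background is at rest, the state $(m,v)$ is $k$-active, and
\[
\cN(t_0)\le L_k^{C_2}\eta_{k+1}.
\]
Choose the next drive and pulse by Proposition~\ref{Step}. Continue the weak solution up to $t_1$ by Lions' existence theorem. The right-hand side of \eqref{N2} is $o(\eta_{k+1})$. Hence the state at $t_1$ is $(k-1)$-active, and
\begin{align}\label{Two}
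\tfrac12\eta_{k+1}\le\|v\|_{\L^2((t_0,t_1)\times\Omega)}\le2L_k^{C_0}\eta_k .
\end{align}
By \eqref{N1}, we get $\cN(t_1)\le L_{k-1}^{C_2}\eta_k$, provided that $C_2$ is large in terms of $C_0$ and the constant in \eqref{N1}, and $k_0$ is large. So the induction continues. After the step $k=k_0+1$, we put $f=0$.

The step $k$ takes time $O(k^{-2})$. For large $k_0$, the total time is therefore less than $T$. By \eqref{Small} and Proposition~\ref{Step}, the forces are bounded by $\delta$, and they are bounded in $\L^\infty(0,T;\W^{1,p}_0)$ for each $p<\infty$, uniformly in $j$. The concatenated solution satisfies the energy inequality on $[0,T]$.

Now let $j\to\infty$. For each $k$, the number of periods, the duration of the pulse and its pressure range over compact sets. We pass to a diagonal subsequence along which they all converge. The forces then converge in $\L^2$ to a force $f$ satisfying (2).

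The background solutions converge to a solution $(\bar\rho,\bar u)$ with data $(\rho_*,0)$. It consists of infinitely many episodes accumulating at $t=0$. Its velocity is smooth for $t>0$ and tends to $0$ in every $\W^{1,p}$ as $t\to0$, by \eqref{Small}. It satisfies the energy equality.

The perturbed initial densities converge uniformly to $\rho_*$. By Lions' compactness theorem, a subsequence of the weak solutions converges to a weak solution $(\rho,u)$ with the same data and the same force $f$. The velocities converge strongly in $\L^2$. So \eqref{Two} for $k=k_0+1$ gives
\[
\|u-\bar u\|_{\L^2((0,T)\times\Omega)}\ge\tfrac12\eta_{k_0+2}>0.\qedhere
\]
\end{proof}

\end{document}
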